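\documentclass[12pt,oneside]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\sa}[1]{\langle #1\rangle}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}

\title{Toric polar Cremona transformations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article we classify the Laurent polynomials with complex coefficients whose toric polar map is birational. Equivalently, we classify the hypersurfaces in an algebraic torus whose complement has Euler characteristic $\pm1$, and hence the complex scalings of toric varieties with maximum likelihood degree one. The answer was known in two variables, where one exceptional conic occurs. We show that this conic starts an infinite family of quadrics, one for each odd cycle. Our main result is that every solution is built from these quadrics and the binomial $1+y$ by iterating a single substitution. As a consequence, a lattice polytope that has maximum likelihood degree one for some complex weights has rational linear precision for some positive weights.
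\end{abstract}

\noindent\emph{MSC2020:} 14E07, 14M25, 52B20, 62R01.

\section{Introduction}

A toric patch in the sense of Krasauskas \cite{Kra} is given by a lattice polytope $P$ and positive weights $w$ on its lattice points. Both are recorded by the Laurent polynomial $f=\sum w_mt^m$. Garcia-Puente and Sottile \cite{GS} showed that the patch has rational linear precision exactly when the \emph{toric polar map}
\[
\pi_f=\Big(\frac{t_1}{f}\frac{\partial f}{\partial t_1},\ldots,\frac{t_d}{f}\frac{\partial f}{\partial t_d}\Big)
\]
is birational. This is also the condition for the associated log-linear model to have a rational maximum likelihood estimator.

The condition makes sense for complex weights, where it becomes topological: the degree of $\pi_f$ is the signed Euler characteristic of the complement of $\{f=0\}$ in the torus \cite{Huh13,FMS}. The same number counts the master integrals of the Euler integrals attached to $f$ \cite{BBKP}. Graf von Bothmer, Ranestad and Sottile \cite{BRS} posed the problem of finding all complex $f$ for which $\pi_f$ is birational, and they solved it for $d=2$. Their list consists of the tensor product patches, the trapezoidal patches (including triangles), and the powers of
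\[
x^2+y^2+z^2-2(xy+xz+yz).
\]
No rescaling makes the coefficients of this conic positive.

For $d\ge3$ it is known that the inverse of $\pi_f$ is a Horn parametrisation \cite{Kap,Huh14,CC}, and there are several constructions. Davies, Duarte, Portakal and Sorea \cite{DDPS} obtain families in every dimension from multinomial staged trees. Fassarella, Medeiros and Salom\~ao \cite{FMS} construct irreducible examples, and Duarte et al.\ \cite{DLL} classify the three-dimensional examples that are toric fibre products. The last two papers describe the classification in higher dimensions as open.

Our main contribution is Theorem~\ref{thm:main}, which solves the problem of \cite{BRS} for every $d$. No positivity, irreducibility or genericity is assumed. The building blocks are $x_1+x_2$ and the quadrics
\[
Q_k=(x_1+\cdots+x_k)^2-4\sum_{j-i>k/2}x_ix_j,\qquad k=3,5,7,\ldots
\]
The first of these is the conic above, up to the sign of a variable. We have not found the others in the literature on this problem. The blocks are combined by the substitution that underlies multinomial staged trees.

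With complex weights, a row of the Horn matrix can change sign on $P$. We control such rows by comparing the volume form of the torus with the hyperplane arrangement of the Horn matrix. This shows that they are organised in odd cycles, and these cycles produce the quadrics. The use of the flats of this arrangement goes back to Dickenstein, Feichtner and Sturmfels \cite{DFS}.

This paper is structured as follows. Section~\ref{sec:pre} contains background material. In Section~\ref{sec:ex} we present the examples and state the main theorem. Section~\ref{sec:horn} studies the rows of the Horn matrix. In Section~\ref{sec:rigid} we determine the polynomials that admit no reduction to fewer variables. In Section~\ref{sec:proof} we prove the main theorem and describe the polytopes that occur.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and conventions}

Let $f\ne0$ be a complex Laurent polynomial in $t_1,\ldots,t_d$ with Newton polytope $P$. We call $f$ \emph{full} if $\dim P=d$. We put $X_f=\{t\in(\C^*)^d:f(t)\neq0\}$. We write $\mld(f)$ for the degree of $\pi_f$, which is $0$ if $\pi_f$ is not dominant. Two Laurent polynomials are \emph{equivalent} if they differ by an invertible monomial change of variables, a rescaling of the variables, and multiplication by a unit. Equivalence preserves $\mld$.

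We work with $F=t_0f=\sum w_mt^m$ on the torus $T=(\C^*)^n$, where $n=d+1$. Let $M$ be the character lattice of $T$ and $N$ its dual. Put $V=M\otimes\C$ and $W=N\otimes\C$, so that $W$ is the space of linear forms on $V$. For $\ell\in W$, let $\theta_\ell$ be the derivation $t^m\mapsto\ell(m)t^m$. A Laurent polynomial $G$ is \emph{$\ell$-homogeneous} if $\theta_\ell G\in\C G$. The degree in $t_0$ is a form $\ell_0\in N$ with $\theta_{\ell_0}F=F$.

For $G=\sum c_mt^m$ we define $\mu_G\colon T\to V$ by $\mu_G(t)=\sum c_mt^m\,m$. Then $\ell\circ\mu_G=\theta_\ell G$, and $\mu_F$ has degree $\mld(f)$.

Let $\sigma$ be the cone of real forms that are nonnegative on the support of $F$. If $f$ is full, the extreme rays of $\sigma$ correspond to the facets of $P$, and $\ell_0$ is an interior point. The complex span of a face $\rho$ is written $\sa\rho$.

\subsection{Maximum likelihood degree and Euler characteristic}

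\begin{theorem}[{\cite[Theorem 1]{Huh13}}]\label{thm:huh}
Let $X$ be a smooth irreducible closed subvariety of dimension $d$ in a torus with coordinates $x_i$. For general exponents $u_i$, the function $\sum u_i\log x_i$ has exactly $(-1)^d\chi(X)$ critical points on $X$.
\end{theorem}

Nondegenerate critical points persist under perturbation, so for arbitrary exponents there are at most $(-1)^d\chi(X)$ of them. Taking $X=\{F=1\}\cong X_f$ gives
\begin{equation}\label{eq:chi}
\mld(f)=(-1)^d\chi(X_f),
\end{equation}
see also \cite{FMS}. In particular $\mld(f)$ depends only on the squarefree part of $f$.

\begin{lemma}\label{lem:full}
We have $\mld(f)\ge1$ if and only if $f$ is full.
\end{lemma}
\begin{proof}
The image of $\mu_F$ lies in the span of the support. Suppose the support spans $V$. Order it by a generic linear weight, choose a basis $m_1,\ldots,m_n$ from it greedily, and let $\ell_1,\ldots,\ell_n$ be the dual basis. The lowest term of $\theta_{\ell_i}F$ is a multiple of $t^{m_i}$, so these polynomials are algebraically independent.
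\end{proof}

\subsection{Valuations on a torus}

By a \emph{valuation} $\nu$ we mean the order of vanishing along a prime divisor on a variety birational to $T$. Its \emph{weight} is the form $m\mapsto\nu(t^m)$. Its \emph{log discrepancy} is $A(\nu)=1+\nu(\omega)$, where $\omega=\bigwedge_i dt_i/t_i$.

We use the following standard inequality \cite[Section 5]{JM}. Suppose $z_1,\ldots,z_c$ are local parameters at the generic point of the centre of $\nu$ on a smooth variety. Then the log discrepancy of $\nu$ on that variety is at least $\sum\nu(z_i)$, with equality exactly when $\nu$ is monomial in the $z_i$.

For primitive $\xi\in N$, let $T/\xi$ be the quotient by the one-parameter subgroup $\xi$. Choose a character $x$ of $\xi$-degree one, and expand Laurent polynomials as $G=\sum x^jG_j$ with $G_j\in\C[T/\xi]$. Applying the inequality on $T$, or on the partial compactification of $T$ along $x=\infty$, gives the next lemma.

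\begin{lemma}\label{lem:val}
\begin{enumerate}
\item We have $A(\nu)\ge0$. Equality holds exactly when $\nu$ is \emph{toric}, that is, when $\nu(\sum c_mt^m)=\min\{\nu(t^m):c_m\neq0\}$.
\item If $\nu$ has weight $0$, then $A(\nu)=1$ exactly when its centre on $T$ is a divisor.
\item Suppose $A(\nu)=1$ and $\nu$ has weight $-a\xi$, with $a\geq1$ and $\xi$ primitive. Then there is an irreducible $Y\in\C[T/\xi]$ with $\nu(G)=\min_j(\ord_YG_j-aj)$ for all $G$. The residue field is $\C(Z)(z)$, where $Z=\{Y=0\}\subset T/\xi$ and $z=xY^a$.
\end{enumerate}
\end{lemma}

\section{Examples and the main theorem}\label{sec:ex}

\subsection{A family of quadrics}

Put $Q_2=x_1+x_2$. For $k=2$ and for odd $k\ge3$, let $q_k(y)=Q_k(1,y_1,\ldots,y_{k-1})$.

For odd $k$, the linear equations $X_i=E_{i-1}+E_{i+1}$, $i\in\Z/k$, can be solved for the $E_i$. This defines a nondegenerate quadratic form
\[
C_k(X)=\sum_{i\in\Z/k}E_iE_{i+1},\qquad\text{with }\ \partial C_k/\partial X_i=E_i.
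\]

\begin{proposition}\label{prop:quadric}
For odd $k\geq3$ we have $Q_k=\pm C_k$ after permuting and rescaling the variables. Moreover $\mld(q_k)=1$ for all the polynomials $q_k$.
\end{proposition}
\begin{proof}
Write $k=2r+1$ and extend the variables by $x_{i+k}=-x_i$. Put $D_i=\sum_{|j-i|\le r}x_j$. Then $Q_k=\sum_{i=1}^kx_iD_i$ and $D_{i-r}+D_{i+r}=2x_i$. The forms $E_j=(-1)^{rj}D_{rj}$ have period $k$. They satisfy $E_{j-1}+E_{j+1}=\pm2x_{rj}$ and $\sum E_jE_{j+1}=(-1)^rQ_k$. This proves the first claim.

Put $g_i=E_{i-1}E_i$, so that $X_i\,\partial C_k/\partial X_i=g_i+g_{i+1}$. The maps $X\mapsto E$ and $g\mapsto(g_i+g_{i+1})_i$ are linear isomorphisms. The map $E\mapsto g$ is birational on projective space, because $g_{i+1}/g_i=E_{i+1}/E_{i-1}$ and $2$ generates $\Z/k$. The case $q_2=1+y$ is clear.
\end{proof}

\subsection{Towers}

\begin{definition}
The constant $1$ is a \emph{tower} in no variables. Suppose $f=\sum w_mt^m$ is a tower. Let $g$ be an affine function with integer coefficients that is nonnegative and not identically zero on the Newton polytope of $f$. Then
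\[
f'(t,y)=\sum_m w_m\,t^m\,q_k(y)^{g(m)}
\]
is a tower in $k-1$ more variables. We say that $f'$ arises from $f$ by a \emph{step}.
\end{definition}

\begin{example}
The trapezoid $(1+s)^a((1+s)^c+t)^b$ arises from $(1+t)^b$ by the step with $k=2$ and $g(j)=a+c(b-j)$. The prismatoids of \cite[Section 3.2]{DDPS} need three steps with $k=2$. The first new block occurs for $d=4$:
\[
Q_5=(x_1+\cdots+x_5)^2-4(x_1x_4+x_1x_5+x_2x_5).
\]
\end{example}

\begin{theorem}\label{thm:main}
For a nonzero complex Laurent polynomial $f$ in $d\ge1$ variables, the following are equivalent:
\begin{enumerate}
\item The toric polar map $\pi_f$ is birational.
\item The complement $X_f$ has Euler characteristic $(-1)^d$.
\item The polynomial $f$ is equivalent to a tower.
\end{enumerate}
\end{theorem}

Statements (1) and (2) are equivalent by \eqref{eq:chi}. To see that (3) implies (1), write $g(m)=g(0)+\sum a_im_i$. Then
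\begin{equation}\label{eq:step}
\pi_{f'}(t,y)=\big(p,\;g(p)\,\pi_{q_k}(y)\big),\qquad p=\pi_f\big(t_1q_k(y)^{a_1},\ldots,t_dq_k(y)^{a_d}\big).
\end{equation}
This map is birational whenever $\pi_f$ is. The rest of the paper proves that (1) implies (3).

\begin{remark}
None of the quadrics can be omitted. Suppose $q_k$, $k\ge3$, were equivalent to a tower with at least two steps. The directions of the last step would be those of a proper face of the Newton simplex, with variables $x_i$, $i\in I$. For $j\notin I$, the part of $Q_k$ spanned by the monomials $x_jx_i$, $i\in I$, would be a power of the last block, up to a unit and rescaling. Hence that block would be linear. Then two variables would enter $Q_k$ only through one linear combination, contradicting nondegeneracy.
\end{remark}

\section{The rows of the Horn matrix}\label{sec:horn}

In this section and the next, $\mu=\mu_F$ is birational. We use it to identify the function fields of $T$ and $V$. Thus a form $\ell\in W$ is also the Laurent polynomial $\theta_\ell F$, and $\ell_0=F$.

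\subsection{Horn forms and faces}

We first recall the argument of Kapranov and Huh \cite{Kap,Huh14}. In coordinates $p_i$ on $V$ we have $\sum p_i\,d\log t_i=d\ell_0$. Take the residue along a prime divisor of $V$ of nonzero weight $b$. It shows that the divisor is the hyperplane $b^\perp$. Hence there is a finite set $B\subset N$ of pairwise nonproportional \emph{Horn forms} such that
\begin{equation}\label{eq:horn}
t^m=c^m\prod_{b\in B}b(p)^{b(m)},\qquad \sum_{b\in B}b=\ell_0 .
\end{equation}
Let $\mathcal A$ be the union of the hyperplanes $b^\perp$. By \eqref{eq:horn}, $\mu$ restricts to an isomorphism from $T\setminus\mu^{-1}(\mathcal A)$ onto $V\setminus\mathcal A$. The Jacobian of $\log t$ is the symmetric bilinear form
\[
H(p)=\sum_{b\in B}\frac{b\otimes b}{b(p)} .
\]
Its inverse $K$ satisfies $K(\ell,\ell')=\theta_\ell\theta_{\ell'}F$. Since $H$ is invertible off $\mathcal A$, there are integers $e_b$ with
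\[
\omega=\Omega\,dp,\qquad \Omega=\det H=\mathrm{const}\cdot\prod_{b\in B}b^{e_b}.
\]
For a subspace $U\subseteq W$ put
\[
s(U)=\sum_{b\in B\cap U}b,\qquad \delta(U)=\dim U+\sum_{b\in B\cap U}e_b .
\]
For $U\neq0$, let $\nu_U$ be the order of vanishing along $U^\perp\subset V$. It has weight $s(U)$ and log discrepancy $\delta(U)$.

To work near $U^\perp$, write $p=y+\e v$ with $y\in U^\perp$ and $v$ in a fixed complement. Then
\begin{equation}\label{eq:exp}
H=\e^{-1}H_U(v)+H^U(y)+O(\e),\qquad
\Omega=\e^{\delta(U)-\dim U}\big(\Omega_U(v)\,\Omega^U(y)+O(\e)\big).
\end{equation}
Here a subscript $U$ collects the Horn forms in $U$, and a superscript collects the others. We regard $H_U$ as a form on $V/U^\perp$.

\begin{lemma}\label{lem:faces}
\begin{enumerate}
\item We have $\delta(U)\ge0$, with equality exactly when $U=\sa\rho$ for a face $\rho$ of $\sigma$. In that case $s(U)$ lies in the relative interior of $\rho$.
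\item We have $e_b\ge-1$. The $b$ with $e_b=-1$ generate the extreme rays of $\sigma$, one for each ray. We call them \emph{facet forms}. No other Horn form lies in $\sigma$.
\item Let $\rho$ be a proper face, and let $F^\rho$ be the sum of the terms of $F$ with exponent in $\rho^\perp$. On the torus with character lattice $M\cap\rho^\perp$, the map $\mu_{F^\rho}$ is birational. For $U\supseteq\sa\rho$, the invariants of $U/\sa\rho$ for $F^\rho$ are $s(U)\bmod\sa\rho$ and $\delta(U)$.
\item If $U=\sa\rho$, then $K$ is regular at $\e=0$, with value $(H^U|_{U^\perp})^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The inequality is Lemma~\ref{lem:val}(1). If $\nu$ is toric with weight in the relative interior of $\rho$, then $\nu(\ell)\geq 0$ for all $\ell\in W$, and $\nu(\ell)>0$ exactly for $\ell\in\sa\rho$.

Suppose $\delta(U)=0$. Then $\nu_U$ is toric, and its weight lies in $\sigma$ because $\nu_U(F)\ge0$. Since $U=\{\ell:\nu_U(\ell)>0\}$, it is the span of a face.

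Conversely, take a toric $\nu$ as above and put $W_j=\{\ell:\nu(\ell)\ge j\}$. Choose linear coordinates on $V$ adapted to this filtration. The log discrepancy of $\nu$ on $V$ is at least the sum of their values, which is $\sum_{j\ge1}\dim W_j$. Adding $\nu(\Omega)$ gives $0=A(\nu)\ge\sum_{j\ge1}\delta(W_j)$. Thus $\delta(\sa\rho)=\delta(W_1)=0$.

(2) The first claims follow from $\delta(\C b)=1+e_b$. Suppose $b$ lies in the relative interior of a face $\rho$. Then $t^m$ vanishes on $b^\perp$ for every $m$ in the support outside $\rho^\perp$. So all of $\sa\rho$ vanishes on $b^\perp$, and $\rho$ is a ray.

(3), (4) Let $U=\sa\rho$ and let $\e\to0$ in \eqref{eq:horn}. The terms of $F$ outside $F^\rho$ tend to zero, and the characters in $\rho^\perp$ have finite nonzero limits. The limits define a rational inverse of $\mu_{F^\rho}$. Its Horn forms arise from $B\setminus U$ by reducing modulo $U$ and adding proportional forms. Its Jacobian is $H^U|_{U^\perp}$. By \eqref{eq:exp},
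\[
\det H_U(v)\cdot\det\big(H^U(y)|_{U^\perp}\big)=\Omega_U(v)\,\Omega^U(y)\neq0 .
\]
So $\det(H^U|_{U^\perp})$ is proportional to $\Omega^U$, and both statements follow.
\end{proof}

\subsection{Contracted divisors}

\begin{definition}
A subspace $U$ is \emph{special} if $\dim U\ge2$, $\delta(U)=1$ and $s(U)=0$. A special subspace is \emph{regular} if $H^U|_{U^\perp}$ is generically nondegenerate.
\end{definition}

A special subspace is spanned by Horn forms, by Lemma~\ref{lem:faces}(1). By Lemma~\ref{lem:val}(2), $\nu_U$ is the order along an irreducible Laurent polynomial $E_U$. Thus $E_U$ divides each nonzero $\ell\in U$ exactly once, and it divides no $\ell\notin U$.

\begin{lemma}\label{lem:special}
Let $U$ be special. There is a quadratic form $\Lambda_U\neq0$ on $V/U^\perp$ with
\begin{equation}\label{eq:Lambda}
\det\big(H^U(y)|_{\C v+U^\perp}\big)=\Lambda_U(v)\,\Omega^U(y).
\end{equation}
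\begin{enumerate}
\item The form $\Lambda_U$ is a product of two Horn forms in $U$, up to a constant. Each $b\in B\cap U$ occurs in it at most $e_b+1$ times, and exactly $e_b+1$ times if $\dim U=2$.
\item If $U$ is regular, then $K$ is regular at $\e=0$, with value
\begin{equation}\label{eq:K}
(H^U|_{U^\perp})^{-1}+r(y)\,\frac{\hat v\otimes\hat v}{\Lambda_U(v)} .
\end{equation}
Here $r\neq0$, and $\hat v\in v+U^\perp$ is $H^U$-orthogonal to $U^\perp$.
\item If $U$ is not regular, then $E_U$ is $\ell$-homogeneous for every $\ell\in U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $H_U(v)(v,\cdot)=s(U)=0$. Hence $\adj H_U=\alpha\,v\otimes v$ for a rational function $\alpha(v)$. Each summand of $H_U$ has rank one, so $\alpha$ has at most simple poles, all along Horn forms in $U$. If $\dim U=2$, each of these poles does occur. Comparing leading terms in \eqref{eq:exp} gives
\[
\alpha(v)\det\big(H^U(y)|_{\C v+U^\perp}\big)=\Omega_U(v)\,\Omega^U(y)\ne0 .
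\]
The determinant is quadratic in $v$. This proves \eqref{eq:Lambda} and (1), with $\Lambda_U=\Omega_U/\alpha$.

It also shows that $K$ tends to the inverse of $H^U|_{\C v+U^\perp}$, which gives (2). In case (3) this inverse vanishes on $U\times U$. So $E_U$ divides $K(\ell,\ell')=\theta_\ell(\ell')$ for all $\ell,\ell'\in U$. Since $E_U$ divides $\ell'\ne0$ exactly once, it divides $\theta_\ell E_U$. Comparing Newton polytopes gives $\theta_\ell E_U\in\C E_U$.
\end{proof}

\begin{remark}\label{rmk:restrict}
Suppose $U$ is regular special, $\sa\rho\subset U$ and $\dim U/\sa\rho\ge2$. Then $U/\sa\rho$ is regular special for $F^\rho$. By \eqref{eq:Lambda}, its quadratic form is the restriction of $\Lambda_U$, up to a nonzero constant.
\end{remark}

\subsection{Lines on a Horn hyperplane}

Fix $-g\in B$ and write $H=-g\otimes g/g+H'$. Suppose that $H'|_{g^\perp}$ has corank one at a general point. It is the Hessian of a function on $g^\perp$. By the classical theorem on Hessians of constant rank, the integral curves of its kernel are lines.

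On a general such line $p+u\eta$ we have $H'(\eta,\cdot)=\lambda g$ for a function $\lambda(u)$. That is,
\[
\sum_{b\neq-g}\frac{b(\eta)\,b}{b(p)+u\,b(\eta)}=\lambda(u)\,g,\qquad \lambda=\sum_i\frac{\kappa_i}{u-u_i},\quad\kappa_i\ne0 .
\]
The Horn forms that vanish at $p_i=p+u_i\eta$ span a subspace $U_i\supsetneq\C g$. Taking residues gives $s(U_i)=(\kappa_i-1)g$. We call the $U_i$ the \emph{classes} of $g$. They do not depend on the general line, and two of them have only the Horn form $-g$ in common.

\begin{lemma}\label{lem:lines}
In this situation there is a function $R\ne0$ such that, on $g^\perp$,
\[
g\adj H=R\,\eta\otimes\eta,\qquad(\adj H)(g,\cdot)=R\,\lambda\,\eta,\qquad\Omega=R\,(\lambda'+\lambda^2).
\]
\end{lemma}
\begin{proof}
Choose $m\in V$ with $g(m)=1$, and complete $\eta$ to a basis of $g^\perp$. Evaluate $H$ at $p+gm$. The block of the remaining basis vectors is invertible. Their pairings with $\eta$ are $O(g)$, and their pairings with $m$ are $O(1)$. Since $H'$ is a Hessian, $\partial_mH'(\eta,\eta)=\partial_\eta H'(\eta,m)=\lambda'$. So the Schur complement on the basis $(m,\eta)$ is
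\[
\begin{pmatrix}-1/g+O(1)&\lambda+O(g)\\ \lambda+O(g)&g\lambda'+O(g^2)\end{pmatrix},
\]
and the three formulas follow.
\end{proof}

\begin{lemma}\label{lem:loops}
Let $-g\in B$ have $e_{-g}=1$. There are no regular special subspaces $U,U'$ with $U\cap U'=\C g$ such that $\Lambda_U$ and $\Lambda_{U'}$ are both proportional to $g^2$.
\end{lemma}
\begin{proof}
Suppose they exist. By \eqref{eq:K}, $K$ has a pole of order at least two along $g^\perp$. So $\adj H=\Omega K$ has a pole there, while $\Omega$ has none. This means that $H'|_{g^\perp}$ has corank one.

By Lemma~\ref{lem:lines} we have $\lambda'+\lambda^2=0$. Moreover $g^2K$ and $gK(g,\cdot)$ are regular along $g^\perp$, with values $c\,\eta\otimes\eta$ and $c\lambda\eta$ for some $c\ne0$. Now take $p=y+\e v$ near $U^\perp$ with $g(v)=0$. By \eqref{eq:K}, after absorbing a constant into $r$,
\[
g^2K=\e^2\big(r\,\hat v\otimes\hat v+O(\e)\big),\qquad gK(g,\cdot)=\e\big(r\,\hat v+O(\e)\big).
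\]
Hence $\lambda\neq0$ and $\eta/\lambda=O(\e)$. It follows that $\lambda=1/(u-u_0)$, so $g$ has a single class $U_0$, and $p-p_0=\eta/\lambda$.

As $\e\to0$, the point $p_0$ tends to the general point $y$ of $U^\perp$. Therefore $U_0\subseteq U$. In the same way $U_0\subseteq U'$, contradicting $U_0\supsetneq\C g$.
\end{proof}

\section{Rigid polynomials}\label{sec:rigid}

\begin{definition}
A \emph{reducing pair} for $F$ consists of a form $\xi\in N$ not proportional to $\ell_0$ and an irreducible $\xi$-homogeneous Laurent polynomial $Y$ that divides $\theta_\xi F$. We call $F$ \emph{rigid} if it is squarefree and has no reducing pair.
\end{definition}

\begin{theorem}\label{thm:rigid}
If $\mld(f)=1$, $d\geq1$ and $F$ is rigid, then $f$ is equivalent to some $q_k$.
\end{theorem}

We assume these hypotheses throughout the section. The theorem follows from Propositions~\ref{prop:simplex} and~\ref{prop:cycles}.

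\subsection{Consequences of rigidity}

\begin{lemma}\label{lem:rigid}
Every special subspace is regular. If $\delta(U)=1$ and $s(U)\in-\sigma$, then $s(U)=0$.
\end{lemma}
\begin{proof}
A special $U$ contains some $\xi\in N$ not proportional to $\ell_0$. If $U$ were not regular, $(\xi,E_U)$ would be a reducing pair by Lemma~\ref{lem:special}(3).

Now suppose $\delta(U)=1$ and $s(U)=-a\xi$, with $a\geq 1$ and $\xi\in\sigma$ primitive. Apply Lemma~\ref{lem:val}(3) to $\nu_U$. We have $F_j=0$ for $j<0$, and $\nu_U(F)\ge0$ gives $Y\mid F_j$ for $j>0$. So $Y\mid\theta_\xi F$, and rigidity forces $\xi=\ell_0$. Then $\nu_U(\theta_\ell F)\ge0$ shows that $Y$ divides every $\theta_\ell F$. Hence $Y^2\mid F$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:two}
Let $-g\in B$ have $e_{-g}=0$. Then $H'|_{g^\perp}$ has corank one, and $g$ has exactly two classes $U_0,U_1$. Both are special. Furthermore, let $U\ni g$ be either the span of a face, or a special subspace with $g\nmid\Lambda_U$. Then $U\supseteq U_0+U_1$.
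\end{lemma}
\begin{proof}
Write $g=a\xi$ with $\xi$ primitive and $a\ge1$, and apply Lemma~\ref{lem:val}(3) to $\nu=\nu_{\C g}$. Since $\nu(\theta_\xi F)=1$, we have $\ord_YF_j\ge aj+1$ for all $j\ne0$. Let $c_j\in\C(Z)$ be the restriction of $F_j/Y^{aj+1}$ to $Z$. For $j<0$ it vanishes, except possibly when $j=-1$ and $a=1$.

Differentiating $F$, we find that on $g^\perp$
\[
p=\mu_{F_0}+\Big(\sum_{j\ge1}(aj+1)c_jz^j\Big)\mu_Y .
\]
The coordinates of $p$ generate the residue field $\C(Z)(z)$. Hence $c_1\neq0$, and $c_j=0$ for $j\ge2$. So the general fibres of $g^\perp\dashrightarrow Z$ are lines with affine parameter $z$. The differential of this map is $H'|_{g^\perp}$, which therefore has corank one.

On $g^\perp$ we have $\theta_\xi F/Y=c_1z-c_{-1}/z$. Thus $xg^a$ is a constant multiple of $z(c_1z-c_{-1}/z)^a$. By \eqref{eq:horn}, its logarithmic derivative along a line is $a\lambda$. This leaves two cases.
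\begin{enumerate}
\item[(i)] If $c_{-1}=0$, then $\lambda=(a+1)/(az)$. There is one class, at $z=0$, and $s(U_0)=\xi$.
\item[(ii)] If $c_{-1}\ne0$, then $a=1$ and $\lambda=1/(z-z_0)+1/(z+z_0)$ with $z_0\ne0$. There are two classes, and $s(U_i)=0$.
\end{enumerate}
In both cases $s(U_i)=j\xi$, where $j\in\{0,1\}$ is the order of $z$ at $p_i$ along the line.

Blow up $U_i^\perp$ in $V$, and let $o$ be the point where a general line meets the exceptional divisor $D$. Near $o$, the preimage of $\mathcal A$ consists of $D$ and the strict transform of $g^\perp$. By \eqref{eq:horn}, the characters of $T/\xi$ are units at $o$. They define a morphism near $o$ that sends $o$ to a general point of $Z$.

The function $z=xY^a$ is regular at $o$, and it vanishes along $D$ to order $j+a\nu_{U_i}(Y)$. Restricting to the line gives $\nu_{U_i}(Y)=0$. So the closure of the image of $D$ contains $Z$ strictly, and $D$ dominates $T/\xi$.

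In case (i), $\nu_{U_0}$ is therefore the order in $x$. Since $\nu_{U_0}(F)\ge0$, we get $F_j=0$ for $j<0$. Then either $(\xi,Y)$ is a reducing pair, or $\xi=\ell_0$ and $Y^2\mid F$. So case (ii) holds. The centre of $\nu_{U_i}$ on $T$ dominates $T/\xi$, so it is a divisor, and $U_i$ is special.

With $\lambda$ as in (ii), Lemma~\ref{lem:lines} shows that $gK$ and $K(g,\cdot)$ are regular along $g^\perp$, with values
\[
gK=\tfrac12(p-p_0)\otimes(p-p_1),\qquad K(g,\cdot)=\tfrac12\big((p-p_0)+(p-p_1)\big).
\]
Let $U$ be as in the last statement. By Lemma~\ref{lem:faces}(4) or \eqref{eq:K}, the value of $K$ at $\e=0$ has no pole along $g(v)=0$, and the value of $K(g,\cdot)$ vanishes there. So for $p=y+\e v$ with $g(v)=0$ we have $gK=O(\e^2)$ and $K(g,\cdot)=O(\e)$.

The vectors $p-p_0$ and $p-p_1$ are parallel, so both are $O(\e)$. Hence $p_0$ and $p_1$ tend to the general point $y$ of $U^\perp$, which gives $U_0,U_1\subseteq U$.
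\end{proof}

\subsection{The Newton polytope is a simplex}

We use a theorem of Wiemeler \cite[Proposition 4.5]{Wie}, reproved in \cite{YM}: \emph{a simple polytope whose two-dimensional faces are triangles or quadrilaterals is combinatorially a product of simplices.}

\begin{proposition}\label{prop:simplex}
The cone $\sigma$ is simplicial.
\end{proposition}
\begin{proof}
Suppose not, and let $\tau$ be a minimal nonsimplicial face. Let $G$ be the multiset containing $e_b$ copies of each $b\in B\cap\sa\tau$ with $e_b>0$. For $U\subseteq\sa\tau$ we have
\begin{equation}\label{eq:delta}
\delta(U)=\dim U-\#\{\text{facet forms in }U\}+|G\cap U| .
\end{equation}
The proper faces of $\tau$ are simplicial and have $\delta=0$, so their spans do not meet $G$.

\smallskip\noindent\emph{Step 1. Up to sign, each element of $G$ lies in the relative interior of $\tau$.}
Let $\rho$ be a face of codimension two in $\tau$, and consider the hyperplanes $U$ of $\sa\tau$ that contain $\rho$. The numbers $\delta(U)-1=\sum_{b\in U\setminus\sa\rho}e_b$ add up to $-2$. The two facets through $\rho$ contribute $-1$ each. All other terms are nonnegative, hence zero.

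So the hyperplane through $b\in G$ also contains a facet form outside $\rho$. Thus $b$ is on the inner side of both facets through $\rho$, or on the outer side of both. The claim follows because the facets of $\tau$ are connected by adjacency.

\smallskip\noindent\emph{Step 2. The combinatorial type of $\tau$.}
Let $\rho$ have codimension three in $\tau$, and pass to $F^\rho$. Then $\tau/\sa\rho$ is the cone over a polygon with vertices $h_1,\ldots,h_l$. By Step 1 and \eqref{eq:delta}, the multiset $G$ for this face consists of $l-3$ interior points of the polygon. Every diagonal contains one of them, since its span has $\delta\ge1$.

There are $l-3$ diagonals at each vertex. So every point of $G$ lies on a diagonal through every vertex. If $l\ge5$, the point on $h_1h_3$ would lie on both $h_2h_4$ and $h_2h_5$. Hence $l\le4$.

By Wiemeler's theorem, the facet forms in $\tau$ split into sets $I_1,\ldots,I_r$ of size at least two, with $r\geq2$. The proper faces of $\tau$ are generated by the subsets that contain no $I_i$. By \eqref{eq:delta}, $|G|=r-1$.

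\smallskip\noindent\emph{Step 3. Tight sets.}
For nonempty $J\subseteq[r]$, let $\sigma_J$ be the cone generated by $\bigcup_{i\in J}I_i$, and let $U_J$ be its span. Omitting one element from each $I_i$, $i\in J$, gives a proper face $\rho_J$ of $\tau$, of dimension $n_J=\sum_{i\in J}(|I_i|-1)$. Since $U_J$ meets the relative interior of $\tau$, we have $\dim U_J\ge n_J+1$.

Call $J$ \emph{tight} if equality holds. Singletons and $[r]$ are tight. If $J$ is tight, the facets of $\sigma_J$ are the possible faces $\rho_J$, and $U_J$ contains no element of $I_i$ for $i\notin J$. Therefore
\begin{equation}\label{eq:tight}
\delta(U_J)=|G\cap U_J|-|J|+1 .
\end{equation}
In particular $|G\cap U_J|\ge|J|$ for every proper tight $J$. Counting dimensions gives two rules for tight sets $J,J'$:
\begin{itemize}
\item If they overlap, their union and intersection are tight, and $U_J\cap U_{J'}=U_{J\cap J'}$.
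\item If they are disjoint and their spans share an element of $G$, then their union is tight and $U_J\cap U_{J'}$ is a line.
\end{itemize}

\underline{Claim:} If $L$ is tight, at least $|L|-1$ elements of $G$ lie in spans of proper tight subsets of $L$.

We use induction on $|L|$, the case $|L|=1$ being empty. Let $L_1$ be a maximal proper tight subset of $L$. Let $L_2,\ldots,L_l$ be the maximal tight subsets of $L\setminus L_1$. By the two rules, they partition $L\setminus L_1$ and their spans share no element of $G$. If none of these spans shares an element with $U_{L_1}$, we obtain $|L|$ elements.

Otherwise $l=2$ by the maximality of $L_1$. For the same reason, the span of a proper tight subset of $L_2$ shares no element of $G$ with $U_{L_1}$. By induction we obtain at least $|G\cap U_{L_1}|+|L_2|-1\ge|L|-1$ elements. This proves the claim.

For $L=[r]$ we have $|G|=r-1$, so the second alternative holds with equality. Thus every maximal proper tight $J\subset[r]$ has the following properties: $\delta(U_J)=1$, the complement $J^c$ is tight, $U_J\cap U_{J^c}$ is a line through an element of $G$, and $G\subset U_J\cup U_{J^c}$.

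Fix such a $J$, and a maximal proper tight $J'\supseteq J^c$. Put $U=U_J$, $U'=U_{J'}$ and $U_0=U\cap U'$. Let $\rho=\rho_{J\cap J'}$, or $\rho=0$ if $J\cap J'=\emptyset$. Then $U_0/\sa\rho$ is a line that meets the relative interior of $\tau/\sa\rho$.

\smallskip\noindent\emph{Step 4. The contradiction.}
For each facet $\rho_J$ of $\sigma_J$, the ray $\sigma_J/\sa{\rho_J}$ is not extreme in $\sigma/\sa{\rho_J}$. Apply Lemma~\ref{lem:faces}(2) to $F^{\rho_J}$. It shows that $s(U)$ is not strictly on the inner side of $\rho_J$. Hence $s(U)\in-\sigma_J$. By Lemma~\ref{lem:rigid}, $U$ is regular special, and so is $U'$.

Every Horn form in $\sa\tau$ with $e_b\neq0$ lies in $U\cup U'$. So for $U_0\subseteq S\subseteq U$,
\[
\delta(S)+\delta(U')=\delta(S+U')+\delta(U_0).
\]
Taking $S=U$ gives $\delta(U_0)=2$. If $S\neq U$, then $S+U'$ is not the span of a face, so $\delta(S)\ge2$. In particular the line $U_0/\sa\rho$ contains a Horn form $-g$ of $F^\rho$ with $e_{-g}=1$.

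Let $\rho'\supseteq\rho$ be a face of codimension two in $\sigma_J$, and take $S=U_0+\sa{\rho'}$. For $F^{\rho'}$, the special plane $U/\sa{\rho'}$ contains a Horn form on the line $S/\sa{\rho'}$, with exponent at least one. By Lemma~\ref{lem:special}(1) and Remark~\ref{rmk:restrict}, the restriction of $\Lambda_U$ to $\rho'^\perp$ is a nonzero multiple of $g^2$.

So each linear factor of $\Lambda_U$ is proportional to $g$ on every edge of the polytope dual to $\sigma_J/\sa\rho$. Since $g$ vanishes at no vertex, the constants of proportionality agree. Hence $\Lambda_U$ restricts to a multiple of $g^2$ on $\rho^\perp$. The same holds for $U'$. This contradicts Lemma~\ref{lem:loops} for $F^\rho$.
\end{proof}

\subsection{Odd cycles}

\begin{proposition}\label{prop:cycles}
The polynomial $f$ is equivalent to some $q_k$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:simplex}, the facet forms are a basis of $W$. Since $\delta(W)=0$, each of the remaining $|B|-n$ Horn forms $-g$ has exponent $0$. We call these forms $g$ \emph{nodes}.

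\smallskip\noindent\emph{Step 1. The nodes form cycles.}
Compare the unit groups of $T\setminus\mu^{-1}(\mathcal A)\cong V\setminus\mathcal A$. It follows that $\mu^{-1}(\mathcal A)$ has exactly $|B|-n$ components $E$, and that the vectors $(\ord_Eb)_{b\in B}$ are linearly independent. In particular there are at most $|B|-n$ special subspaces.

Each node $g$ has two special classes, and neither contains the other. By Lemma~\ref{lem:two}, $g$ divides $\Lambda_U$ for both of them. Each $\Lambda_U$ is a product of two distinct nodes, by Lemma~\ref{lem:special}(1). Counting incidences, we conclude that every component $E$ is some $E_U$, and that each special $U$ is a class of both factors of $\Lambda_U$.

Regard $U$ as an edge joining these two nodes. The resulting graph is a disjoint union of cycles. We say that a subspace \emph{contains a cycle} if it contains all of its edges. The last statement of Lemma~\ref{lem:two} propagates along a cycle, and gives three facts.
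\begin{itemize}
\item If the span of a face contains a node, it contains the cycle of that node.
\item If an edge contains a node of another cycle, it contains that cycle.
\item An edge contains only two nodes of its own cycle. Otherwise it would contain both classes of one of its endpoints.
\end{itemize}

Order the cycles by the largest dimension of their edges. The square matrix $(\ord_{E_U}g)$, indexed by edges and nodes, is then block triangular. Its diagonal blocks are the incidence matrices of the cycles.

Each vector $(\ord_{E_U}b)_{b\in B}$ is a linear relation among the Horn forms, because $s(U)=0$. A relation that involves no node is zero. So the square matrix is invertible, and every cycle has odd length.

\smallskip\noindent\emph{Step 2. The cycles are nested.}
Since $\delta(U)=1$, an edge $U$ contains exactly $\dim U-1$ facet forms. Let $\tau_U$ be the face that they generate, and write $s(\tau)$ for $s(\sa\tau)$. We claim that the endpoints $g,g'$ of $U$ satisfy
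\begin{equation}\label{eq:ends}
g+g'=s(\tau_U).
\end{equation}
Neither endpoint lies in $\sa{\tau_U}$, since $U\not\subseteq\sa{\tau_U}$. Any other node in $U$ belongs to a cycle whose edges are proper subspaces of $U$. By induction on $\dim U$, sums of adjacent nodes of that cycle lie in $\sa{\tau_U}$. The cycle is odd, so its nodes lie in $\sa{\tau_U}$ too. Now \eqref{eq:ends} is the equation $s(U)=0$.

Fix a facet form $h$. For a face $\tau\ni h$, let $c(\tau)>0$ be the coefficient of $h$ in $s(\tau)$. Summing \eqref{eq:ends} over the cycles in $\sa\tau$ gives
\[
c(\tau)=1-\tfrac12\sum_{h\in U\subseteq\sa\tau}c(\tau_U),
\]
where $U$ runs over edges. Call an edge $U\ni h$ \emph{lowest} for $h$ if $\sa{\tau_U}$ contains no edge through $h$. In that case $c(\tau_U)=1$. Since $c(\sigma)>0$, there is at most one lowest edge. By descent, every other edge $U'\ni h$ contains it inside $\sa{\tau_{U'}}$, and so contains its cycle.

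\smallskip\noindent\emph{Step 3. The linear case.}
Suppose that $h/h'$ is a unit of $\C[T]$ for two distinct facet forms, say $h/h'=ct^m$. By \eqref{eq:horn}, $h(m)=1$ and $h'(m)=-1$. Then $Y=1+ct^m$ is irreducible and $(h+h')$-homogeneous. It divides $\theta_{h+h'}F=h'Y$. By rigidity $h+h'$ is proportional to $\ell_0$, so $n=2$.

If there are no cycles, then all facet forms are units, so $n=2$. Then $F=h+h'$, and $f$ is equivalent to $q_2$. If there is a cycle, then $n\ge3$, because an edge is a proper subspace of dimension at least two. In that case no quotient $h/h'$ is a unit.

\smallskip\noindent\emph{Step 4. The quadratic case.}
Take a first cycle in the order of Step 1. Let its nodes be $g_i$, $i\in\Z/k$, and let $U_i$ be the edge joining $g_i$ and $g_{i+1}$. Each $U_i$ is lowest for every facet form in it, so no facet form lies in two of the $U_i$.

Put $E_i=E_{U_i}$, and let $R$ be the product of the $E_U$ over all edges $U$ that contain this cycle. By Steps 1 and 2, up to units,
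\[
g_i=E_{i-1}E_iR,\qquad h=E_iR\quad\text{for each facet form }h\in U_i .
\]
By Step 3, $U_i$ contains a single facet form $h_i$. So $h_i=g_i+g_{i+1}$ by \eqref{eq:ends}. Since $k$ is odd, we can multiply $R$ and the $E_i$ by units so that $g_i=E_{i-1}E_iR$ holds exactly. Then each $X_i=E_{i-1}+E_{i+1}=h_i/(E_iR)$ is a unit. For $\gamma=\sum g_i=\frac12\sum h_i$ we obtain
\[
\theta_\gamma F=R\cdot C_k(X_1,\ldots,X_k).
\]

The quotient $E_j/E_i$ is a Laurent monomial in the nodes. Hence $X_i/X_j$ is $h_i/h_j$ times such a monomial. Write $X_i/X_j=ct^m$ for $i\neq j$. By \eqref{eq:horn}, $h_i(m)=1$, $h_j(m)=-1$, and all other facet forms vanish on $m$. In particular $\gamma(m)=0$, and the characters $X_i/X_k$, $i\ne k$, are independent.

Thus $C_k(X)$ is a $\gamma$-homogeneous nonunit, and by rigidity $\gamma$ is proportional to $\ell_0$. As $\ell_0$ is interior to $\sigma$, we get $n=k$. The cycle spans $W$, so $R$ is a unit, and $F$ is a unit times $C_k(X)$.

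Finally, the $h_i$ embed $M\cap\ell_0^\perp$ in the lattice of integer vectors with sum zero. The exponents of the $X_i/X_k$ map to a basis of that lattice, so they form a basis of $M\cap\ell_0^\perp$. By Proposition~\ref{prop:quadric}, $f$ is equivalent to $q_k$.
\end{proof}

\section{Polynomials and polytopes of maximum likelihood degree one}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Call a nontrivial subtorus of $(\C^*)^d$ \emph{good} if the restriction of $f$ to a general orbit has $\mld=1$.

\begin{lemma}\label{lem:reduce}
If $\mld(f)=1$ and $F$ has a reducing pair $(\xi,Y)$, then there is a proper good subtorus.
\end{lemma}
\begin{proof}
As a factor of $\theta_\xi F$, the polynomial $Y$ is $\ell_0$-homogeneous. We may therefore regard it as a polynomial on $(\C^*)^d$. It divides every $\xi$-homogeneous component of $F$ of nonzero degree. So $X_f\cap\{Y=0\}$ is invariant under the nontrivial one-parameter subgroup induced by $\xi$. Its Euler characteristic is $0$, and $\chi(X_{fY})=(-1)^d$.

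Write $(\C^*)^d=T'\times T''$ so that, up to a unit, $Y$ is a full polynomial on $T''$. Both factors are nontrivial. Fix a general $t''_0$. By Lemma~\ref{lem:full}, it is a nondegenerate critical point of $\log Y-\langle p'',\log t''\rangle$, where $p''=\pi_Y(t_0'')$.

The restriction $f(\cdot,t_0'')$ is full, so $l=\mld f(\cdot,t_0'')\geq1$. For general $p'$, the function $\log f(\cdot,t''_0)-\langle p',\log t'\rangle$ has $l$ nondegenerate critical points. Now consider
\[
\log Y-\langle p'',\log t''\rangle+\e\big(\log f-\langle p',\log t'\rangle\big).
\]
Divide its critical equations in $t'$ by $\e$. At $\e=0$ the system is block triangular, with $l$ nondegenerate solutions over $t_0''$. They persist for small $\e\ne0$. Theorem~\ref{thm:huh}, applied to $X_{fY}$, gives $l=1$.
\end{proof}

\begin{proof}[Proof that (1) implies (3)]
We first prove the following statement by induction on $d$.

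\smallskip\noindent$(*)$ \emph{After a monomial change of variables and a rescaling, the variables split into blocks $t^{(1)},\ldots,t^{(r)}$ with the following property. There are rational functions
\[
\phi_j=q_{k_j}\big(u^{(j)}_1t^{(j)}_1,\ldots,u^{(j)}_{k_j-1}t^{(j)}_{k_j-1}\big),
\]
in which each $u^{(j)}_i$ is a Laurent monomial in $\phi_{j+1},\ldots,\phi_r$, such that every irreducible factor of $f$ is a unit times a Laurent monomial in the $\phi_j$.}

\smallskip
The whole torus is good. Choose a minimal good subtorus $T'$, and write $(\C^*)^d=T'\times T''$. There are only countably many subtori. So for very general $t''$, the restriction $f(\cdot,t'')$ has no proper good subtorus. By Lemma~\ref{lem:reduce} its squarefree part is rigid. By Theorem~\ref{thm:rigid}, $f(\cdot,t'')$ is equivalent to a power of some $q_k$.

The discrete data of this equivalence range over a countable set, so one choice works for a Zariski dense set of $t''$. After changing coordinates on $T'$ and dividing by a monomial, we get
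\[
f=c\cdot q_k(u_1t'_1,\ldots,u_{k-1}t'_{k-1})^b .
\]
Here $c$ and the $u_i$ are determined by the constant and linear coefficients in $t'$, so they are rational functions of $t''$.

As a polynomial in $t'$, $f$ has a simplex as Newton polytope. Its vertex coefficients are the Laurent polynomials $c$ and $cu_i^D$, where $D=b\deg q_k$. Let $f''$ be their product. Over $X_{f''}$, all fibres of $X_f\to T''$ are isomorphic to $X_{q_k}$.

The $D$-th power of any coefficient of $f$ is a constant times the product of the vertex coefficients, raised to its lattice distances from the opposite facets. So over a zero of $f''$, the restriction of $f$ is supported on a facet of the simplex. The fibre there has Euler characteristic $0$. Hence $\chi(X_f)=\chi(X_{q_k})\,\chi(X_{f''})$, and $\mld(f'')=1$ unless $T''$ is trivial.

By induction, $(*)$ holds for $f''$, with functions $\phi_2,\ldots,\phi_r$. Each of $c$ and the $u_i$ is a unit times a Laurent monomial in these. Absorb the unit in $u_i$ into the variable $t_i'$, and put $\phi_1=q_k(u_1t_1',\ldots,u_{k-1}t'_{k-1})$. This function is irreducible over $\C(T'')$. So, up to a unit, an irreducible factor of $f$ either divides $c$ or equals $\phi_1$ times a divisor of $c$. This proves $(*)$.

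Up to equivalence we now have $f=\prod\phi_j^{b_j}$ with $b_j\in\Z$. Each $\phi_j$ is a power series with constant term $1$, so $f$ is an ordinary polynomial. Put $y=t^{(r)}$, and let $\bar f=\sum w_mt^m$ be the specialisation of $f$ at $y=0$. It is a product of the same kind with $r-1$ blocks. The triangular form of the $\phi_j$ gives
\[
f=\sum_m w_m\,t^m\,q_{k_r}(y)^{g(m)},\qquad g(m)=b_r+\sum_ia_im_i,
\]
where $a_i$ is the exponent of $\phi_r$ in the multiplier of $t_i$.

Since $f$ is a polynomial, $g\ge0$ on the support of $\bar f$. Since $f$ is full, $\bar f$ is full and $g$ is not identically zero. By induction on $r$, $\bar f$ is a tower, and therefore so is $f$.
\end{proof}

\subsection{Polytopes arising from towers}

Let $\Delta$ be the standard simplex of dimension $k-1$. A step replaces the Newton polytope $P$ by
\[
\{(m,u):m\in P,\ u\in g(m)\deg(q_k)\,\Delta\}.
\]
Iterated constructions of this kind go back to Nakajima's work on toric complete intersections \cite{Nak}. The quadrics give new weights on these polytopes, but they give no new polytopes.

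\begin{corollary}
Let $P$ be the Newton polytope of a complex Laurent polynomial $f$ with $\mld(f)=1$. Then there are positive weights $w$ on all the lattice points of $P$ such that $(P,w)$ has rational linear precision.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main} we may assume that $f$ is a tower. In each step with $k\geq 3$, replace $q_k$ by $(1+y_1+\cdots+y_{k-1})^2$. The Newton polytope does not change, and by induction every lattice point receives a positive coefficient. By \eqref{eq:step} the toric polar map is still birational. The result now follows from \cite{GS}.
\end{proof}

\begin{remark}
The quadrics cannot be seen with positive weights. A tower that uses some $q_k$ with $k\ge3$ has a face on which it is a monomial times a power of $q_k$. The variables $x_1,x_{(k+1)/2},x_k$ then give a smaller face that carries a power of $Q_3$. Its edges carry powers of $x_1+x_2$, $x_2+x_3$ and $x_1-x_3$, and no rescaling makes all three positive. This explains why the quadrics are absent from the patches and staged tree models of \cite{DDPS}.
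\end{remark}

\begin{thebibliography}{99}\small
\bibitem{BBKP} T. Bitoun, C. Bogner, R. P. Klausen and E. Panzer, \emph{Feynman integral relations from parametric annihilators}, Lett. Math. Phys. 109 (2019).
\bibitem{BRS} H.-C. Graf von Bothmer, K. Ranestad and F. Sottile, \emph{Linear precision for toric surface patches}, Found. Comput. Math. 10 (2010).
\bibitem{CC} P. Clarke and D. A. Cox, \emph{Moment maps, strict linear precision, and maximum likelihood degree one}, Adv. Math. 370 (2020).
\bibitem{DDPS} I. Davies, E. Duarte, I. Portakal and M.-\c S. Sorea, \emph{Families of polytopes with rational linear precision in higher dimensions}, arXiv:2109.08151.
\bibitem{DFS} A. Dickenstein, E. M. Feichtner and B. Sturmfels, \emph{Tropical discriminants}, J. Amer. Math. Soc. 20 (2007).
\bibitem{DLL} E. Duarte, F. Lazzeri, B. Li, L. Piazza, B. Reinke and N. Wolf, \emph{Maximum likelihood degrees of 3D polytopes built from polygons of ML degree one}, arXiv:2611.20286.
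\bibitem{FMS} T. Fassarella, N. Medeiros and R. Salom\~ao, \emph{Toric polar maps and characteristic classes}, arXiv:2205.03957.
\bibitem{GS} L. D. Garcia-Puente and F. Sottile, \emph{Linear precision for parametric patches}, Adv. Comput. Math. 33 (2010).
\bibitem{Huh13} J. Huh, \emph{The maximum likelihood degree of a very affine variety}, Compos. Math. 149 (2013).
\bibitem{Huh14} J. Huh, \emph{Varieties with maximum likelihood degree one}, J. Algebr. Stat. 5 (2014).
\bibitem{JM} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem{Kap} M. M. Kapranov, \emph{A characterization of $A$-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. 290 (1991).
\bibitem{Kra} R. Krasauskas, \emph{Toric surface patches}, Adv. Comput. Math. 17 (2002).
\bibitem{Nak} H. Nakajima, \emph{Affine torus embeddings which are complete intersections}, T\^ohoku Math. J. 38 (1986).
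\bibitem{Wie} M. Wiemeler, \emph{Torus manifolds and non-negative curvature}, J. Lond. Math. Soc. 91 (2015).
\bibitem{YM} L. Yu and M. Masuda, \emph{On descriptions of products of simplices}, arXiv:1609.05761.
\end{thebibliography}

\end{document}
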